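\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{mainthm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\vd}{\mathrm d}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\eee}{\mathrm e}
\DeclareMathOperator{\Ric}{Ric}

\title[Mixing and chaos for wave maps]{Exponential mixing and chaos for wave maps into Ricci-flat manifolds in dimension $1+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

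\begin{document}

\begin{abstract}
We consider wave maps from $\bR^{1+1}$ to a closed Ricci-flat manifold in thermal equilibrium. We solve the equation globally for Brownian data on a light cone, and obtain a stationary random field with the Gibbs distribution at every time. The law of this field is unchanged when time and space are exchanged. Its restriction to any time-like line is a Brownian motion, and the time evolution is Bernoulli and exponentially mixing. The Markov property behind these facts characterises Ricci-flat targets.

For simply connected Calabi--Yau, $G_2$ and $\mathrm{Spin}(7)$ targets, we then prove that the evolution is chaotic. Along each time-like ray, the logarithm of the Green function of the linearised equation is almost surely of the order of $\sqrt{t^2-x^2}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
Let $M$ be a closed connected Riemannian manifold of dimension $d\geq1$. A \emph{wave map} is a critical point $\psi:\bR^{1+1}\to M$ of the action $\frac12\iint(|\partial_t\psi|^2-|\partial_x\psi|^2)\ud x\ud t$. Set $(u,v):=(t+x,t-x)$ and $\phi(u,v):=\psi(t,x)$. With $D$ denoting the covariant derivative, the characteristic Cauchy problem on $[0,\infty)^2$ is
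\begin{equation}\label{eq:wm}
D_v\partial_u\phi=0,\qquad \phi(u,0)=\phi_+(u),\qquad \phi(0,v)=\phi_-(v).
\end{equation}

The equation is Hamiltonian. Its Gibbs distribution has the formal density
\[
\exp\Big({-}\frac\beta2\int\big(|\partial_t\psi|^2+|\partial_x\psi|^2\big)\ud x\Big),
\]
which describes a Brownian path $\psi(t,\cdot)$ together with a white noise $\partial_t\psi(t,\cdot)$ tangent to $M$ along it. A dilation of space-time changes $\beta$, so all positive temperatures are equivalent. We take $\beta=\frac12$.

For $M=\mathbb S^d$, Brze\'zniak and Jendrej \cite{BJ} proposed to describe thermal equilibrium by taking independent Brownian motions as the data $\phi_\pm$. They obtained a stationary random field as a subsequential limit of a numerical scheme. Once such a field is available, the basic problems of Statistical Mechanics concern its long time behaviour:
\begin{itemize}
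\item Does the field forget its past, and at what rate?
\item Do small perturbations of the data grow exponentially?
\end{itemize}
The evolution is deterministic and reversible, so neither property can be attributed to an external noise.

\subsection{Main results}
We answer the first question for all Ricci-flat targets, and the second for the simply connected ones of special holonomy. The basic example is a K3 surface with one of Yau's metrics \cite{Yau}; see \cite{Joyce} for others.

We describe the boundary data by a triple $(U_0,a,b)$. Here $U_0:\bR^d\to T_yM$ is an orthonormal frame at a point $y$, and $a,b$ are paths in $\bR^d$ starting from $0$. The paths $\phi_+$ and $\phi_-$ are the Cartan developments of $a$ and $b$ from $U_0$.

In the three theorems below, $a$ and $b$ are independent standard Brownian motions, and $\ba,\bb$ are their Stratonovich rough paths. For $z=(u,v)$, we let $\cF_z=\cF_{u,v}$ be the completed $\sigma$-algebra generated by $a|_{[0,u]}$ and $b|_{[0,v]}$.

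\begin{mainthm}\label{thm:1}
If $M$ is Ricci-flat, then the following holds for every $U_0$.
\begin{enumerate}
\item Almost surely, there is a continuous map $\phi:[0,\infty)^2\to M$ with the following property. Whenever piecewise smooth paths $a^n,b^n$ converge to $\ba,\bb$ as rough paths on bounded intervals, the classical solutions of \eqref{eq:wm} with data $(U_0,a^n,b^n)$ converge to $\phi$ locally uniformly. The law $\bP_y$ of $\phi$ depends only on $y$.
\item For every $z\in[0,\infty)^2$, the conditional law of $\phi(z+\cdot)$ given $\cF_z$ is $\bP_{\phi(z)}$.
\end{enumerate}
Conversely, if \textup{(1)} and \textup{(2)} hold for every $U_0$, then $M$ is Ricci-flat.
\end{mainthm}

The dyadic piecewise linear approximations of $a$ and $b$ are admissible in (1). The equation itself is neither discretised nor renormalised.

Let $\Delta$ be the Laplace--Beltrami operator, $\lambda_1>0$ its spectral gap, and $\vd y$ the normalised volume measure. We fix an isometric embedding $M\subset\bR^N$ and write $\pi_y$ for the orthogonal projection onto $T_yM$.

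\begin{mainthm}\label{thm:2}
Let $M$ be Ricci-flat. The law $\int\bP_y\ud y$ extends uniquely to a translation invariant law $\bP$ on $C(\bR^{1+1};M)$, which has the following properties.
\begin{enumerate}
\item \textup{(Duality)} The fields $\psi(t,x)$ and $\psi(x,t)$ have the same law.
\item \textup{(Correlations)} For every $1$-Lipschitz function $x(\cdot)$, the process $\psi(t,x(t))$ is the stationary diffusion with generator $\Delta$. For all $f,g\in L^2(M)$ and all $(t,x)$,
\begin{equation}\label{eq:two-point}
\bE\big[f(\psi(0,0))\,g(\psi(t,x))\big]=\int_M f\,\eee^{\max(|t|,|x|)\Delta}g\ud y.
\end{equation}
\item \textup{(Exponential mixing)} Let $t'-t\geq|x'-x|$. If $F\in L^2(\bP)$ depends only on the field in the backward light cone of $(t,x)$, and $G\in L^2(\bP)$ only on the field in the forward light cone of $(t',x')$, then
\[
|\mathrm{Cov}(F,G)|\leq \eee^{-\lambda_1(t'-t)}\|F\|_{L^2}\|G\|_{L^2}.
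\]
\item \textup{(Bernoulli property)} For every $\epsilon>0$, the field is almost surely determined by its restriction to $\{|t|\leq\epsilon\}$. Every time-like or space-like translation is isomorphic to a Bernoulli shift.
\item \textup{(Gibbs distribution)} For $\chi\in C_c^\infty(\bR)$, the map $t\mapsto\int\chi\,\psi(t,\cdot)\ud x$ has a derivative $\langle\partial_t\psi(t),\chi\rangle$ in $L^2(\bP)$. For fixed $t$, the path $\psi(t,\cdot)$ is the stationary diffusion with generator $\Delta$. Given this path, $\langle\partial_t\psi(t),\chi\rangle$ is a centred Gaussian vector with covariance $2\int\chi(x)^2\pi_{\psi(t,x)}\ud x$.
\end{enumerate}
\end{mainthm}

Formula \eqref{eq:two-point} shows that the rate in (3) is optimal.

We turn to the second question. Fix a unit vector $\xi\in\bR^d$. Along a classical wave map, let $J$ solve the linearised equation
\begin{equation}\label{eq:jacobi}
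\begin{gathered}
D_vD_uJ=R(\partial_v\phi,J)\partial_u\phi,\\
J(0,0)=U_0\xi,\qquad D_uJ(u,0)=0,\qquad D_vJ(0,v)=0.
\end{gathered}
\end{equation}
Extended by zero outside the cone, $J$ is the retarded Green function. Up to a constant factor, it is the response of $\psi(t,x)$ to an impulse given at the origin. In the setting of Theorem~\ref{thm:1}, the fields $J$ of the approximations converge locally uniformly, and we denote their limit by $J$ as well. It is a derivative of $\phi$ with respect to the data, see Remark~\ref{rem:derivative}.

We have $|J|=1$ on the boundary of the cone. If $M$ is flat, then $|J|=1$ everywhere. Note that $\sqrt{uv}=\sqrt{t^2-x^2}$ is the proper time.

\begin{mainthm}\label{thm:3}
Let $M$ be Ricci-flat and simply connected. There are constants $c,C,\delta>0$, depending only on $M$, with the following properties.
\begin{enumerate}
\item For all $u,v\geq0$, we have $C^{-1}\eee^{c\sqrt{uv}}\leq\bE|J(u,v)|^2\leq C\eee^{C\sqrt{uv}}$.
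\item Suppose that the holonomy algebra of $M$ contains no endomorphism of rank two. Then $\bE|J(u,v)|^{-\delta}\leq C\eee^{-c\sqrt{uv}}$ for all $u,v\geq0$. Moreover, for all $u,v>0$, almost surely
\begin{equation}\label{eq:lyap}
c\sqrt{uv}\leq\liminf_{s\to\infty}\frac{\log|J(su,sv)|}{s}\leq\limsup_{s\to\infty}\frac{\log|J(su,sv)|}{s}\leq C\sqrt{uv}.
\end{equation}
\end{enumerate}
\end{mainthm}

The assumption in (2) holds for Ricci-flat K\"ahler manifolds, since a non-zero element of $\mathfrak{su}(m)$ has real rank at least four. It also holds whenever $M$ has a non-zero parallel spinor, since a decomposable two-form acts invertibly on spinors. This includes the holonomy groups $G_2$ and $\mathrm{Spin}(7)$. For all these targets, the Lyapunov exponent is positive at every positive temperature and at every velocity below the speed of light.

\subsection{Related works}
Bringmann, L\"uhrmann and Staffilani \cite{BLS} proved almost sure local well-posedness for Brownian initial data and any closed target. Bringmann \cite{Br} proved global well-posedness and invariance of the Gibbs measure for compact Lie groups. These works and \cite{BJ} concern the construction of the dynamics, and their global results do not cover any curved Ricci-flat target.

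Concerning ergodic properties in infinite volume, we mention the work of Lanford and Lebowitz \cite{LL} on harmonic crystals and that of McKean \cite{McK} on the sinh-Gordon equation, which already uses characteristic data. A recent preprint of Zhang and Liu \cite{ZL} proves mixing for the KdV flow with white noise data. These systems are linear or completely integrable. We know of no earlier nonlinear Hamiltonian PDE whose Gibbs state has been shown to be exponentially mixing with a positive Lyapunov exponent. For numerical observations of exponential growth inside a cone in a classical spin chain, see \cite{Das}.

Theorem~\ref{thm:2} is a continuum counterpart of the lattice models which are solved by exchanging space and time. These include coupled cat maps \cite{GO}, dual-unitary quantum circuits \cite{BKP}, and their classical versions \cite{CDKP,Lak}. Here the role of dual-unitarity is played by the equation $\Ric=0$. The same equation is the condition for one-loop scale invariance of the quantum sigma model \cite{Fri}, although we make no use of this.

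Several ingredients come from earlier work. For smooth $a$, problem \eqref{eq:wm} is a version of Driver's flow on path space \cite{Dri}, in which the starting point is allowed to move. Driver showed that his flow acts on the driving Brownian motion by an adapted rotation and a drift involving the Ricci tensor. Lemma~\ref{lem:theta} is the corresponding fact for rough $a$. Norris \cite{Nor} developed a two-parameter stochastic calculus for hyperbolic equations on manifolds. Lyons and Qian \cite{LQ} studied such flows using rough paths, and Bailleul \cite{Bai} wrote them as ordinary differential equations in a space of controlled paths. We follow Bailleul's formulation, with a second rough path as the driver. Our passage from local to global solutions is Bourgain's argument \cite{Bou}.

Our results have three limitations. They do not cover spheres of dimension at least two, where by Theorem~\ref{thm:1} the mechanism fails. As in \cite{BJ}, the data are posed on null lines, and we do not identify our field with the local solution of \cite{BLS} issued from $\{t=0\}$. Finally, we do not prove that the two limits in \eqref{eq:lyap} agree.

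\subsection{Organisation of the paper}
Section~\ref{sec:rough} is deterministic. We write \eqref{eq:wm} and \eqref{eq:jacobi} in moving frames and solve them locally for rough data.

In Section~\ref{sec:random}, we prove Theorems~\ref{thm:1} and \ref{thm:2}. On a vertical line, the solution is the development of $\int h\circ\vd b$, where $h$ is the holonomy around a rectangle. If $\Ric=0$, this integral has no It\^o correction. Every vertical line thus carries a Brownian motion, even after conditioning on $a$.

In Section~\ref{sec:chaos}, we prove Theorem~\ref{thm:3}. A second cancellation makes $J$ a martingale in both null directions, with diffusion coefficients in the holonomy algebra. The absence of elements of rank two makes a negative power of $|J|$ a supermartingale. It decreases by a definite factor across every rectangle of area one, because the curvature prevents the two diffusion coefficients from being small together.

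\subsection{Notation}
We write $(e_i)$ for the standard basis of $\bR^d$ and sum over repeated indices. Matrices carry the Hilbert--Schmidt norm. The $(u,v)$-plane is ordered coordinatewise, and $u$ is the horizontal coordinate.

The orthonormal frame bundle is $O(M)$, and $H_i$ are its standard horizontal vector fields. We write $UK$ for the vertical vector at $U\in O(M)$ generated by $K\in\mathfrak{so}(d)$. Our conventions are $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and
\[
\Omega_U(w,w'):=U^{-1}R(Uw,Uw')U,\qquad \Ric_Uw:=\Omega_U(w,e_i)e_i.
\]
Integrals against $\vd\bb$ are rough integrals. When $b$ is a Brownian motion, integrals against $\vd b$ are It\^o integrals. Facts (R1)--(R4) about rough paths are stated in the Appendix.

\section{Well-posedness for rough boundary data}\label{sec:rough}

\subsection{Classical solutions in moving frames}
Let $a$ and $b$ be piecewise smooth. Then \eqref{eq:wm} has a unique global solution, which is smooth on each product of intervals on which $a$ and $b$ are smooth. Indeed, Picard iteration solves the problem on squares whose size depends only on $\sup|\partial_u\phi|$ and $\sup|\partial_v\phi|$. These quantities are controlled by the data, since $\partial_v|\partial_u\phi|^2=\partial_u|\partial_v\phi|^2=0$. Compare \cite[Section 2]{BJ}.

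Let $U(u,v)$ be the parallel transport of $U_0$ along the image of the broken line $(0,0)\to(u,0)\to(u,v)$. Let $V(u,v)$ be its transport along $(0,0)\to(0,v)\to(u,v)$, and set $h:=U^{-1}V\in O(d)$. Since $D_vU=0$ and $D_uV=0$, equation \eqref{eq:wm} gives
\[
\partial_u\phi=U\dot a,\qquad\partial_v\phi=V\dot b.
\]
Hence $U(u,\cdot)$ is the horizontal development of $B(u,\cdot)$, and $V(\cdot,v)$ is that of $A(\cdot,v)$, where
\begin{equation}\label{eq:AB}
B(u,v):=\int_0^vh(u,\cdot)\ud b,\qquad A(u,v):=\int_0^uh(\cdot,v)^\top\vd a.
\end{equation}
We have $D_vD_uU=R(\partial_v\phi,\partial_u\phi)U$ and $D_uU(u,0)=0$. Thus $D_uU=UK_i\dot a^i$, where
\begin{equation}\label{eq:K}
K_i(u,v):=\int_0^v\Omega_U(h\ud b,e_i).
\end{equation}
Together with $D_u(Uh)=0$, this yields the closed system
\begin{equation}\label{eq:frames}
\partial_uU=\big(H_i(U)+UK_i\big)\dot a^i,\qquad\partial_uh=-K_ih\,\dot a^i.
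\end{equation}
At $u=0$, $U$ is the development of $b$ and $h=I$.

Let $J$ solve \eqref{eq:jacobi}. Define skew-symmetric endomorphisms $P,Q$ of $T_\phi M$ by
\[
D_vP=R(\partial_v\phi,J),\quad P(u,0)=0,\qquad D_uQ=R(\partial_u\phi,J),\quad Q(0,v)=0.
\]
They belong to the holonomy algebra at $\phi$, being integrals of parallel transports of curvature endomorphisms. By the first Bianchi identity, \eqref{eq:jacobi} is symmetric in $u$ and $v$. Integrating it once gives
\[
D_uJ=P\,\partial_u\phi,\qquad D_vJ=Q\,\partial_v\phi.
\]
Put $X_i:=Ue_i$. From $D_vD_uP=D_uD_vP+[R(\partial_v\phi,\partial_u\phi),P]$ we obtain $D_uP=US_iU^{-1}\dot a^i$, where
\begin{equation}\label{eq:S}
S_i:=\int_0^vU^{-1}\Big((\nabla_{X_i}R)(V\vd b,J)+R(V\vd b,PX_i)+[R(V\vd b,X_i),P]\Big)U.
\end{equation}
The components $j:=V^{-1}J$, $p:=V^{-1}PV$ and $q:=V^{-1}QV$ therefore satisfy
\begin{equation}\label{eq:jpq}
\partial_uj=ph^\top e_i\,\dot a^i,\qquad\partial_up=h^\top S_ih\,\dot a^i,\qquad\partial_uq=\Omega_V(h^\top e_i,j)\,\dot a^i.
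\end{equation}
At $u=0$, we have $j=\xi$, $q=0$ and $p=\int_0^v\Omega_V(\vd b,\xi)$. This system is linear in $(j,p,q)$.

\begin{lemma}\label{lem:traces}
If $M$ is Ricci-flat, then $K_ie_i=0$ and $S_ie_i=0$.
\end{lemma}
\begin{proof}
The first sum equals $\int_0^v\Ric_Uh\ud b$. For the second, we must evaluate
\[
(\nabla_{X_i}R)(Y,J)X_i+\big(R(Y,PX_i)X_i+R(Y,X_i)PX_i\big)-P\Ric Y
\]
for $Y=\partial_v\phi$. The first term vanishes because, by the contracted second Bianchi identity, $R$ is divergence-free. The bracket equals
\[
\langle PX_i,X_k\rangle\big(R(Y,X_k)X_i+R(Y,X_i)X_k\big),
\]
which vanishes because $P$ is skew-symmetric.
\end{proof}

\subsection{Local well-posedness}
Embed $O(M)$ in a Euclidean space, and extend all the functions of a frame which appear above to smooth compactly supported functions. Let $\ba,\bb$ be rough paths and $T>0$. Let $\cD_\bb$ be the space of paths on $[0,T]$ controlled by $\bb$.

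We read \eqref{eq:K} and \eqref{eq:S} as rough integrals against $\bb$, with $V=Uh$. By (R1), the formula
\[
\cV_i(U,h):=\big(H_i(U)+UK_i,\,-K_ih\big)
\]
defines smooth vector fields on $\cD_\bb$. Thus \eqref{eq:frames} becomes the rough differential equation
\begin{equation}\label{eq:rde}
\vd Z=\cV_i(Z)\ud\ba^i,\qquad Z(u)=(U,h)(u,\cdot)\in\cD_\bb.
\end{equation}
Its initial value consists of the development of $\bb$ and the constant $I$, the latter with Gubinelli derivative zero. Let $\zeta(T)\in(0,\infty]$ be the maximal time of existence. We interpret \eqref{eq:jpq} in the same way.

\begin{proposition}\label{prop:local}
The following holds for any closed $M$.
\begin{enumerate}
\item The solution of \eqref{eq:jpq} exists on $[0,\zeta(T))$. The solutions for different values of $T$ are compatible, and $\zeta$ is non-increasing.
\item The condition $\zeta(T)>u$ defines an open set of data $(U_0,\ba|_{[0,u]},\bb|_{[0,T]})$. On this set, $(U,h,j,p,q)$ depends continuously on the data as a controlled path in $v$, uniformly on $[0,u]$.
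\item For piecewise smooth data, the solution is the classical one.
\item There is $C_1=C_1(M,T)$ such that $\zeta(T)>\Lambda^{-C_1}$ whenever $\Lambda\geq2$, $\|\ba\|_{[0,1]}\leq\Lambda$ and $\|\bb\|_{[0,T]}\leq\Lambda$.
\end{enumerate}
\end{proposition}
\begin{proof}
By linearity, we may normalise $(j,p,q)$ to have norm at most one at the start of each application of (R2). The time step then depends only on bounds for $Z$, $\ba$ and $\bb$. Hence $(j,p,q)$ exists as long as $Z$ does. Restriction to a shorter interval $[0,T']$ commutes with the vector fields, which completes the proof of (1).

Statement (2) is Lemma~\ref{lem:stability}. For piecewise smooth data, rough integrals are Riemann integrals. The system \eqref{eq:frames}, \eqref{eq:jpq} is then an ordinary differential equation in $C([0,T])$ with a locally Lipschitz right hand side, and uniqueness gives (3). Statement (4) follows from the polynomial bounds in (R1) and (R2).
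\end{proof}

By (2) and (3), identities for classical solutions pass to rough ones. In particular $U\in O(M)$, $h\in O(d)$, and Lemma~\ref{lem:traces} remains valid. We define $\phi$ as the base point of $U$, and set $V:=Uh$, $J:=Vj$, $P:=VpV^{-1}$, $Q:=VqV^{-1}$. The last two still lie in the holonomy algebra.

By (R3), the path $B(u,\cdot)=\int h\ud\bb$ has a lift $\bB(u,\cdot)$ which depends continuously on the data. Its development from $U(u,0)$ is $U(u,\cdot)$.

\begin{remark}\label{rem:derivative}
Solve \eqref{eq:rde} with the driver $s\mapsto s\xi$ for small $s\geq 0$. This deforms $(U_0,\bb)$ into $(U_0^s,\bb^s):=(U(s,0),\bB(s,\cdot))$. Deform $\ba$ in the same way. For classical data, the variation of the boundary paths is the parallel transport of $U_0^s\xi$. The corresponding solutions therefore satisfy $\phi^s-\phi^0=\int_0^sJ^{s'}\vd s'$ in $\bR^N$. By Proposition~\ref{prop:local}, this identity persists for rough data and small $s$, on any closed rectangle where $\phi^0$ exists. Thus $J=\partial_s\phi^s|_{s=0}$.
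\end{remark}

\section{Wave maps with Brownian boundary data}\label{sec:random}

From now on, $a$ and $b$ are independent Brownian motions.

\subsection{The It\^o correction}
Let $h'_k$ be the Gubinelli derivative of $h(u,\cdot)$ with respect to $b^k$, and set $\theta:=h'_ke_k$. For fixed $u$, put
\[
\sigma_u:=\sup\{v>0:u<\zeta(v)\},\qquad\sup\emptyset:=0.
\]
By Proposition~\ref{prop:local}, $\sigma_u$ is a stopping time for $(\cF_{u,v})_v$. Before $\sigma_u$, the solution on the vertical line and its Gubinelli derivative are adapted.

\begin{lemma}\label{lem:theta}
For any closed $M$, wherever the solution exists,
\begin{equation}\label{eq:theta}
\theta(u,v)=h(u,v)\int_0^u\big(h^\top\Ric_U\big)(\cdot,v)\ud\ba.
\end{equation}
If $M$ is Ricci-flat, then for every $u$ there is an $(\cF_{\infty,v})_v$-Brownian motion whose Stratonovich lift agrees with $\bB(u,\cdot)$ on $[0,T]$, almost surely on $\{u<\zeta(T)\}$.
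\end{lemma}
\begin{proof}
The Gubinelli derivative of $-K_ih$ with respect to $b^k$ is
\[
-K_ih'_k-\Omega_U(he_k,e_i)h.
\]
Apply the bounded linear map $Z\mapsto h'_k(v)e_k$ to \eqref{eq:rde}. Since $(he_k)$ is an orthonormal basis, we obtain
\[
\vd\theta=\big({-}K_i\theta+\Ric_Ue_i\big)\ud\ba^i.
\]
Also $\vd h^\top=h^\top K_i\ud\ba^i$ and $\theta(0,v)=0$. The product rule gives \eqref{eq:theta}.

Suppose that $\Ric=0$, so that $\theta=0$. Let $\tilde h$ equal $h(u,\cdot)$ before $\sigma_u$, and $I$ afterwards. By L\'evy's theorem, $\int\tilde h\ud b$ is an $(\cF_{\infty,v})_v$-Brownian motion. Before $\sigma_u$, Lemma~\ref{lem:ito} gives
\begin{align*}
\int he_k\ud\bb^k&=\int h\ud b+\frac12\int\theta\ud v=\int h\ud b,\\
\int B\otimes he_k\ud\bb^k&=\int B\otimes\vd B+\frac12\int\big(he_k\otimes he_k+B\otimes\theta\big)\ud v=\int B\otimes\vd B+\frac v2I.
\end{align*}
These are the two levels of the Stratonovich lift.
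\end{proof}

\subsection{Global solutions and the Markov property}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
In Steps 1--3, $M$ is Ricci-flat.

\smallskip\noindent\textbf{Step 1: Restarting the equation.}
Let $u_1<\zeta(T)$, $h_1:=h(u_1,\cdot)$ and $\bB:=\bB(u_1,\cdot)$. Let $\tilde Z$ solve \eqref{eq:rde} in $\cD_\bB$, with initial frame $U(u_1,0)$ and with the increments of $\ba$ after $u_1$ as the driver. By (R3), the map
\[
\cD_\bB\to\cD_\bb,\qquad(\tilde U,\tilde h)\mapsto(\tilde U,\tilde hh_1)
\]
is bounded and linear. It intertwines the vector fields, because
\[
\int\Omega_{\tilde U}(\tilde h\ud\bB,e_i)=\int\Omega_{\tilde U}(\tilde hh_1\ud\bb,e_i).
\]
The image of $\tilde Z(0)$ has the same underlying path as $Z(u_1)$, so by (R4) the two coincide. The image of $\tilde Z$ therefore continues $Z$. By Proposition~\ref{prop:local}, for $\Lambda\geq2$ we have $\zeta(T)>u_1+\Lambda^{-C_1}$ as soon as $\|\ba\|_{[u_1,u_1+1]}\leq\Lambda$ and $\|\bB\|_{[0,T]}\leq\Lambda$.

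\smallskip\noindent\textbf{Step 2: Global existence.}
Let $\tau:=\Lambda^{-C_1}$. If $\zeta(T)\leq T$, apply Step 1 at the last multiple of $\tau$ strictly before $\zeta(T)$. Using Lemma~\ref{lem:theta}, we obtain
\begin{align*}
\bP(\zeta(T)\leq T)&\leq\bP\big(\|\ba\|_{[0,T+1]}>\Lambda\big)+\sum_{0\leq k\leq T/\tau}\bP\big(k\tau<\zeta(T),\ \|\bB(k\tau,\cdot)\|_{[0,T]}>\Lambda\big)\\
&\leq(2+T\Lambda^{C_1})\,\bP\big(\|\ba\|_{[0,T+1]}>\Lambda\big).
\end{align*}
By (R4), this tends to zero as $\Lambda\to\infty$. Since $\zeta$ is non-increasing, almost surely $\zeta\equiv\infty$. Proposition~\ref{prop:local} now gives the convergence in (1), as well as the convergence of the fields $J$. The law of $\phi$ depends only on $y$ because the law of $(a,b)$ is invariant under rotations.

The same argument applies with $u$ and $v$ exchanged. It yields the same solution, since both are limits of the classical ones. In particular, \eqref{eq:AB} holds with It\^o integrals. For each $v$, the path $A(\cdot,v)$ is an $(\cF_{u,\infty})_u$-Brownian motion, and its Stratonovich lift $\bA(\cdot,v)$ is the limit of the lifts of the approximations.

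\smallskip\noindent\textbf{Step 3: The Markov property.}
Let $z=(u_0,v_0)$. For classical solutions, $\phi(z+\cdot)$ has the data $(U(z),\tilde a,\tilde b)$, where
\[
\tilde a(s):=h(z)\big(A(u_0+s,v_0)-A(z)\big),\qquad\tilde b(s):=B(u_0,v_0+s)-B(z).
\]
For Brownian data, $\tilde b$ is a Brownian motion independent of $\cF_{\infty,v_0}$. The path $\tilde a$ is $\cF_{\infty,v_0}$-measurable, and is a Brownian motion independent of $\cF_{u_0,\infty}$. Hence $\tilde a$, $\tilde b$ and $\cF_z$ are independent.

The shifted data of the approximations converge to $U(z)$ and the Stratonovich lifts of $\tilde a,\tilde b$. By Step 2 and Proposition~\ref{prop:local}, $\phi(z+\cdot)$ is the solution with these data. This proves (2).

\smallskip\noindent\textbf{Step 4: The converse.}
Assume (1) and (2), and fix $u$ and $f\in C^\infty(M)$. By (2), the process
\[
f(\phi(u,v))-\frac12\int_0^v\Delta f(\phi(u,v'))\ud v'
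\]
is an $(\cF_{u,v})_v$-martingale. Before $\sigma_u$, the map $\phi$ is the solution from Proposition~\ref{prop:local}, and the increments of $f(\phi(u,\cdot))$ are given by $\int\langle\nabla f,Uh\ud\bb\rangle$. By Lemma~\ref{lem:ito}, this integral has drift $\frac12\big(\Delta f+\langle\nabla f,U\theta\rangle\big)$. As $f$ is arbitrary, $\theta(u,\cdot)=0$ before $\sigma_u$.

By continuity, almost surely $\theta(u,0)=0$ for all $u<\zeta(1)$. Since $h(u,0)=I$, formula \eqref{eq:theta} shows that the quadratic variation of $\theta(\cdot,0)$ is $\int|\Ric_{U(u,0)}|^2\ud u$. Thus $\Ric_{U_0}=0$.
\end{proof}

\subsection{The equilibrium field}

\begin{proof}[Proof of Theorem~\ref{thm:2}, parts \textup{(1)--(4)}]
Let $z=(u,v)\leq z'=(u',v')$. Applying the Markov property first at $(u',v)$ and then at $z$, we get
\begin{equation}\label{eq:heat}
\bE\big[g(\phi(z'))\mid\cF_z\big]=\big(\eee^{\frac12(u'-u+v'-v)\Delta}g\big)(\phi(z))=\big(\eee^{(t'-t)\Delta}g\big)(\phi(z)).
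\end{equation}
If $y$ is uniformly distributed, then so is each $\phi(z)$. By the Markov property, $\int\bP_y\ud y$ is invariant under translations by $z\geq0$. Kolmogorov's extension theorem gives $\bP$.

Under $\bP$, the Markov property and \eqref{eq:heat} hold with $\cF_z$ replaced by the $\sigma$-algebra of the backward cone of $z$. This follows from stationarity, by exhausting the cone with rectangles.

\smallskip\noindent\textbf{Duality.}
Take $U_0$ distributed according to the normalised Liouville measure on $O(M)$, independently of $(a,b)$. Fix a rectangle $[0,u_0]\times[0,v_0]$. For classical solutions, $\phi(u,v_0-v)$ is the wave map with the data
\begin{equation}\label{eq:reflected}
\big(V(0,v_0),\ A(\cdot,v_0),\ b(v_0-\cdot)-b(v_0)\big).
\end{equation}
The fields $H_i$ are divergence-free. Hence $U_0\mapsto V(0,v_0)$ preserves the Liouville measure for each piecewise smooth $b$, and by continuity for each rough path $\bb$. For Brownian data, $V(0,v_0)$ thus has the law of $U_0$ and is independent of $b$. Moreover, $A(\cdot,v_0)$ is a Brownian motion independent of $(U_0,b)$.

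The triple \eqref{eq:reflected} therefore has the law of $(U_0,a,b)$. As in Step 3 above, $\phi(u,v_0-v)$ is the solution with these data. By stationarity, $\bP$ is invariant under $v\mapsto-v$, which is the exchange of $t$ and $x$. This proves (1). The law $\bP$ is also invariant under $u\leftrightarrow v$, and hence under $u\mapsto-u$.

\smallskip\noindent\textbf{Correlations and mixing.}
The first claim in (2) is \eqref{eq:heat}. It gives \eqref{eq:two-point} for $t\geq|x|$, and the symmetries give the other cases.

In (3), we may assume $\bE G=0$. Set $g(y):=\bE[G\mid\phi(z')=y]$. The conditional expectation of $G$ given the backward cone of $z$ is $(\eee^{(t'-t)\Delta}g)(\phi(z))$. Since $\int g\ud y=0$ and $\|g\|_{L^2}\leq\|G\|_{L^2}$, the spectral gap gives (3).

\smallskip\noindent\textbf{The Bernoulli property.}
The field on a rectangle is a measurable function of its restriction to the lower and left sides. Indeed, after a measurable choice of a frame at the corner, $a$ and $b$ are the stochastic anti-developments of these sides. By the reflection symmetries, any two adjacent sides determine the field on the rectangle.

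Let $u_0,v_0>0$, and consider the staircase made of the segments
\[
(ku_0,kv_0)\to((k+1)u_0,kv_0)\to((k+1)u_0,(k+1)v_0),\qquad k\in\mathbb Z.
\]
The field on the staircase determines the field on the two neighbouring diagonals of rectangles, and by induction on the whole plane. Applied to a reflected staircase with small steps, this proves the first claim in (4).

By \eqref{eq:heat}, the field on the staircase is a stationary Brownian motion. Translation by $(u_0,v_0)$ is thus isomorphic to the shift of this process by $u_0+v_0$. The heat kernel converges uniformly to $1$, so every finite partition of path space which depends on a bounded time interval is weak Bernoulli. Such a partition generates a Bernoulli factor, and an increasing limit of Bernoulli factors is Bernoulli \cite{Orn}. Hence the shift is Bernoulli. The other signs of $u_0$ and $v_0$ follow by symmetry.
\end{proof}

\subsection{Link with the Gibbs distribution}

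\begin{proof}[Proof of Theorem~\ref{thm:2}, part \textup{(5)}]
We may take $t=0$. The law of $\psi(0,\cdot)$ is given by (1) and (2).

\smallskip\noindent\textbf{Step 1: Existence of the velocity.}
Let $f$ be a coordinate function of $\bR^N$, with coefficients $f_k$ in an orthonormal eigenbasis of $-\Delta$. By \eqref{eq:two-point},
\[
\bE\big[f(\phi(0,0))f(\phi(u,v))\big]=\sum_kf_k^2\,\eee^{-\lambda_k|u|/2}\eee^{-\lambda_k|v|/2}.
\]
The Fourier transform of $-\partial_u^2\eee^{-\lambda|u|/2}$ is bounded by $\lambda$, and $\sum_k\lambda_k^2f_k^2<\infty$. Hence the random distribution $\cN:=\partial_u\partial_v\phi$ extends to a bounded operator from $L^2(\bR^2)$ to $L^2(\bP;\bR^N)$. It maps the indicator of a rectangle to the rectangular increment of $\phi$.

For $I=[x_1,x_2]$, let $T_I$ be the triangle in $\{t\geq0\}$ with base $\{0\}\times I$ and null sides. Set
\begin{align*}
\Pi_0(I)&:=2\psi\big(\tfrac{x_2-x_1}2,\tfrac{x_1+x_2}2\big)-\psi(0,x_1)-\psi(0,x_2),\\
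\Pi(I)&:=\Pi_0(I)-2\cN(\mathbf 1_{T_I}).
\end{align*}
The triangle over two adjacent intervals is the union of their triangles and a rectangle. This shows that $\Pi$ is additive. Thus $\Pi([x_1,x_2])=G(x_2)-G(x_1)$ for an $L^2$-continuous process $G$.

Take $I=[x-\epsilon,x+\epsilon]$, multiply the definition of $\Pi(I)$ by $\chi(x)/(2\epsilon)$, and integrate in $x$. The operator $\cN$ is then applied to a uniformly bounded function supported on a set of area $O(\epsilon)$. We obtain
\[
\lim_{\epsilon\to0^+}\int\chi(x)\,\frac{\psi(\epsilon,x)-\psi(0,x)}\epsilon\ud x=-\int\chi'G\ud x\qquad\text{in }L^2(\bP).
\]
Time translations act by a strongly continuous unitary group, so the derivative is two-sided.

\smallskip\noindent\textbf{Step 2: Its law.}
Divide the line into intervals $I_k$ of dyadic length $\epsilon$. Let $\gamma^\epsilon$ be the field along the null sides of the triangles $T_{I_k}$, parametrised by $r=2x$. By (1) and (2), it has the law of a stationary Brownian motion $\gamma$ with generator $\frac12\Delta$. It converges locally uniformly to $r\mapsto\psi(0,r/2)$.

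Let $s_\epsilon(r)$ equal $1$ on the rising sides and $-1$ on the falling sides. If $I$ has dyadic endpoints, then in $L^2(\bP)$
\[
\Pi(I)=\sum_{I_k\subset I}\Pi_0(I_k)+O(\sqrt\epsilon)=\int_{2I}s_\epsilon\ud\gamma^\epsilon+O(\sqrt\epsilon).
\]
On a bounded interval, $\vd\gamma$ is the sum of a bounded drift and $W\vd w$, where $W$ is a horizontal lift of $\gamma$ and $w$ is a Brownian motion in $\bR^d$. Since $s_\epsilon\to0$ weakly in $L^2$, the drift does not contribute in the limit. Since also $s_\epsilon^2=1$, the Gaussian pair $(w,\int s_\epsilon\vd w)$ converges in law to a pair $(w,w')$ of independent Brownian motions.

Approximate $W$ by adapted step processes. By It\^o's isometry, the resulting error is small uniformly in $\epsilon$. It follows that $(\gamma,\int s_\epsilon\vd\gamma)$ converges in finite-dimensional distributions to $(\gamma,\int W\vd w')$, with $w'$ independent of $W$. Hence, given $\psi(0,\cdot)$, the process $G$ has independent centred Gaussian increments, with covariance $2\int_I\pi_{\psi(0,x)}\ud x$ over $I$.
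\end{proof}

\section{Growth of the Green function}\label{sec:chaos}

Throughout this section, $M$ is Ricci-flat and simply connected. The constants $c,C>0$ depend only on $M$ and may change from line to line.

\subsection{The Green function as a martingale}

\begin{lemma}\label{lem:ito-system}
On each horizontal line, almost surely,
\begin{equation}\label{eq:ito-system}
\vd j=p\ud A,\qquad\vd q=\Omega_V(\vd A,j)+\frac12\Omega_V(e_i,pe_i)\ud u.
\end{equation}
The same equations hold on each vertical line for the components in the frame $U$, with $B$ in place of $A$ and with $P$ and $Q$ exchanged.
\end{lemma}
\begin{proof}
We evaluate the rough version of \eqref{eq:jpq} at a fixed $v$ and apply Lemma~\ref{lem:ito} in the variable $u$. With respect to $a^i$, the Gubinelli derivative of $h^\top$ is $h^\top K_i$, and that of $V=Uh$ is the horizontal lift of $X_i$. The drift of $j$ is therefore one half of
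\[
h^\top S_ie_i+ph^\top K_ie_i,
\]
which vanishes by Lemma~\ref{lem:traces}. The drift of $q$ is one half of
\[
V^{-1}(\nabla_{X_i}R)(X_i,J)V+\Omega_V(h^\top K_ie_i,j)+\Omega_V(h^\top e_i,ph^\top e_i).
\]
The first term vanishes since $R$ is divergence-free, and the second by Lemma~\ref{lem:traces}. The third does not depend on the choice of orthonormal basis. The statement about vertical lines follows by symmetry.
\end{proof}

\begin{lemma}\label{lem:upper}
We have $\bE|J(u,v)|^2\leq4\eee^{C\sqrt{uv}}$. The functions $\bE|P|^2$ and $\bE|Q|^2$ are locally bounded.
\end{lemma}
\begin{proof}
Let $\chi_n(z)$ be the indicator of the event that $|J|+|P|+|Q|\leq n$ on the rectangle $[0,z]$. It is adapted and non-increasing in both variables. Let $\mathsf j,\mathsf p,\mathsf q$ be the $L^2(\bP)$ norms of $\chi_nJ,\chi_nP,\chi_nQ$.

On $\{\chi_n(z)=1\}$, we may insert $\chi_n$ into the integrals from Lemma~\ref{lem:ito-system} which end at $z$. It\^o's isometry then gives, for a fixed constant $C_0$,
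\begin{gather*}
\mathsf j\leq1+\Big(\int_0^u\mathsf p^2\ud u'\Big)^{1/2},\\
\mathsf q\leq C_0\Big(\int_0^u\mathsf j^2\ud u'\Big)^{1/2}+C_0\int_0^u\mathsf p\ud u',\qquad
\mathsf p\leq C_0\Big(\int_0^v\mathsf j^2\ud v'\Big)^{1/2}+C_0\int_0^v\mathsf q\ud v'.
\end{gather*}
Choose $\kappa,\mu>0$ with $\sqrt{\kappa\mu}=6C_0$. Write $[f]:=\sup_{u,v\geq0}\eee^{-\kappa u-\mu v}f(u,v)$ and
\[
\Sigma:=\kappa^{-1/2}[\mathsf p]+\mu^{-1/2}[\mathsf q]<\infty.
\]
The inequalities above yield $[\mathsf j]\leq1+\Sigma$ and $\Sigma\leq\frac16(2[\mathsf j]+\Sigma)$. Hence $\Sigma\leq\frac23$ and $[\mathsf j]\leq2$. Let $n\to\infty$. For $uv>0$, the choice $\kappa=6C_0\sqrt{v/u}$ gives the bound on $J$. For $uv=0$, we have $|J|=1$.
\end{proof}

Consider an increasing broken line with horizontal and vertical segments. By the last two lemmas, the components of $J$ in a parallel frame along this line form a square integrable martingale. Its quadratic variation is $\int(|P|^2\vd u+|Q|^2\vd v)$.

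\subsection{A rectangle of area one}
Our aim is to bound this quadratic variation from below, relative to $|J|^2$. We begin with the only place where simple connectivity is used.

\begin{lemma}\label{lem:nondeg}
Let $W$ be the horizontal Brownian motion in $O(M)$, started from any frame. For all $w\in\bR^d$ and $L\geq1$,
\[
\bE\int_0^L\sum_i|\Omega_{W(r)}(e_i,w)|^2\ud r\geq cL|w|^2.
\]
\end{lemma}
\begin{proof}
By the Markov property, it suffices to take $L=1$. By continuity and compactness, it suffices to show that the expectation is positive for each initial frame and each $w\neq0$.

Suppose that it vanishes. By the support theorem, the parallel transport $Y$ of $W(0)w$ along any smooth path satisfies $R(\cdot,Y)=0$. The symmetries of $R$ give $R(\cdot,\cdot)Y=0$. By the Ambrose--Singer theorem, the holonomy algebra annihilates $W(0)w$. Since $M$ is simply connected, $W(0)w$ extends to a parallel vector field, and this field is a gradient. A gradient on a closed manifold has a zero, which is a contradiction.
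\end{proof}

Fix $L\geq1$, a point $z_0=(u_0,v_0)$, and $z_1=(u_1,v_1):=(u_0+L,v_0+L^{-1})$. For $s\in[v_0,v_1]$, let $\Gamma_s$ be the broken line
\[
z_0\to(u_0,s)\to(u_1,s)\to z_1.
\]
On $\{J(z_0)\neq0\}$, let $Y^s$ be the components of $J/|J(z_0)|$ in a parallel frame along $\Gamma_s$. Let $\rho_s$ be the first point of $\Gamma_s$ where $|Y^s|=2$, or $z_1$ if there is none. We write $\langle Y^s\rangle$ for the sum of the quadratic variations of the components.

\begin{lemma}\label{lem:cell}
There is $\eta=\eta(M)>0$ with the following property. Let $\Theta$ be $\cF_{z_0}$-measurable. Suppose that for every $s\in[v_0,v_1]$
\[
\bE\big[\langle Y^s\rangle_{\rho_s}\mid\cF_{z_0}\big]\leq\Theta\qquad\text{almost surely on }\{J(z_0)\neq0\}.
\]
Then $\Theta\geq\eta$ almost surely on $\{J(z_0)\neq0\}$.
\end{lemma}
\begin{proof}
Let $\eta\leq\frac18$, and suppose that the event $\{J(z_0)\neq0,\ \Theta<\eta\}$ has positive probability. We condition on this event and divide $J,P,Q$ by $|J(z_0)|$. Neither operation affects \eqref{eq:ito-system} beyond $z_0$.

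For every $s$, we now have $\bE\langle Y^s\rangle_{\rho_s}\leq\eta$. Chebyshev's inequality for the stopped martingale gives
\begin{equation}\label{eq:cheb}
\bP\big(\sup|Y^s|\geq2\big)\leq\eta,\qquad\bP\big(|J(u_0,s)|<\tfrac12\big)\leq4\eta\leq\tfrac12.
\end{equation}
For a matrix $X$, set $\omega(X):=\min(1,|X|^2/L)$. Note that $\omega(X+X')\leq2\omega(X)+2\omega(X')$.

\smallskip\noindent\textbf{Step 1: $Q$ is small on the right side.}
The line $\Gamma_{v_0}$ contains the right side of the rectangle. Its contribution to the quadratic variation is $\int_{v_0}^{v_1}|q(u_1,s)|^2\ud s$. Using \eqref{eq:cheb}, we obtain
\begin{equation}\label{eq:small}
L\int_{v_0}^{v_1}\bE\,\omega(q(u_1,s))\ud s\leq2\eta.
\end{equation}

\smallskip\noindent\textbf{Step 2: The equation for $Q$ at height $s$.}
Fix $s$ and omit it from the arguments of $j,p,q,V,A$. By \eqref{eq:ito-system}, $q(u_1)=q(u_0)+m+e$, where
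\begin{align*}
m&:=\int_{u_0}^{u_1}\Omega_V\big(\vd A,j(u_0)\big),\\
e&:=\int_{u_0}^{u_1}\Omega_V\big(\vd A,j-j(u_0)\big)+\frac12\int_{u_0}^{u_1}\Omega_V(e_i,pe_i)\ud u.
\end{align*}
Restrict both integrals in $e$ to the part of the segment before $\rho_s$. Each of them then has second moment at most $CL\,\bE\langle Y^s\rangle_{\rho_s}$. For the first, this follows by applying It\^o's isometry twice. For the second, it follows from the Cauchy--Schwarz inequality. With \eqref{eq:cheb}, we get
\begin{equation}\label{eq:error}
\bE\,\omega(e)\leq C\eta.
\end{equation}

\smallskip\noindent\textbf{Step 3: The main term is not small.}
In this step, $\bE'$ denotes the conditional expectation given $\cF_{u_0,s}$. The frame $V$ is the horizontal Brownian motion driven by $A$. Lemma~\ref{lem:nondeg} and Burkholder's inequality give
\[
\bE'm=0,\qquad\bE'|m|^2\geq cL|j(u_0)|^2,\qquad\bE'|m|^4\leq CL^2|j(u_0)|^4.
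\]
Hence $X:=q(u_0)+m$ satisfies
\[
\bE'|X|^2=|q(u_0)|^2+\bE'|m|^2,\qquad\bE'|X|^4\leq C\big(\bE'|X|^2\big)^2,
\]
whatever the value of $q(u_0)$. By the Paley--Zygmund inequality, $|X|^2\geq cL|j(u_0)|^2$ with conditional probability at least $c$. Together with \eqref{eq:cheb}, this gives $\bE\,\omega(X)\geq c$.

\smallskip
Since $X=q(u_1)-e$, we conclude from \eqref{eq:error} that $c\leq2\bE\,\omega(q(u_1,s))+C\eta$ for every $s$. Averaging over $s$ and using \eqref{eq:small}, we find $c\leq C\eta$. This is impossible if $\eta$ is small enough.
\end{proof}

\subsection{Positivity of the Lyapunov exponent}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
We keep the notation introduced before Lemma~\ref{lem:cell}.

\smallskip\noindent\textbf{Step 1: The second moment.}
The upper bound is Lemma~\ref{lem:upper}. For every $s$, the quantity
\[
\Theta:=|J(z_0)|^{-2}\,\bE\big[|J(z_1)|^2\mid\cF_{z_0}\big]-1
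\]
is the conditional expectation of the total quadratic variation of $Y^s$. Lemma~\ref{lem:cell} gives
\[
\bE|J(z_1)|^2\geq(1+\eta)\,\bE|J(z_0)|^2.
\]
By symmetry, we may assume $u\geq v>0$. Take $L:=\sqrt{u/v}$ and $n:=\lfloor\sqrt{uv}\rfloor$, so that $(nL,n/L)\leq(u,v)$. Since $\bE|J|^2$ is non-decreasing in both variables, $\bE|J(u,v)|^2\geq(1+\eta)^n$. This proves (1).

\smallskip\noindent\textbf{Step 2: A negative moment.}
A non-zero skew-symmetric matrix $p$ satisfies $\|p\|_{\mathrm{op}}^2\leq\frac12|p|^2$, with equality exactly when its rank is two. Under the assumption of (2), compactness of the unit sphere of the holonomy algebra provides $\delta,c>0$ such that
\[
|p|^2-(2+\delta)\|p\|_{\mathrm{op}}^2\geq c|p|^2
\]
for all $p$ in this algebra. By \eqref{eq:ito-system} and It\^o's formula, as long as $j\neq0$ the drift of $|j|^{-\delta}$ on a horizontal line is
\[
-\frac\delta2|j|^{-\delta-2}\Big(|p|^2-(2+\delta)\frac{|p^\top j|^2}{|j|^2}\Big)\leq-c|j|^{-\delta-2}|p|^2.
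\]
The same bound holds on vertical lines, with $Q$ in place of $P$.

Along a fixed increasing broken line from the origin, $|J|^{-\delta}$ stopped when $|J|=\epsilon$ is thus a supermartingale starting from $1$. The level $\epsilon$ is reached with probability at most $\epsilon^\delta$. Hence $J$ almost surely does not vanish on the line. Letting $\epsilon\to0$ and using Fatou's lemma, we obtain for every $s$
\[
1-|J(z_0)|^{\delta}\,\bE\big[|J(z_1)|^{-\delta}\mid\cF_{z_0}\big]\geq c\,2^{-\delta-2}\,\bE\big[\langle Y^s\rangle_{\rho_s}\mid\cF_{z_0}\big].
\]
By Lemma~\ref{lem:cell}, the left hand side is at least some $\eta'=\eta'(M)\in(0,1)$. Iterating as in Step 1 gives
\[
\bE|J(u,v)|^{-\delta}\leq(1-\eta')^{\lfloor\sqrt{uv}\rfloor}.
\]

\smallskip\noindent\textbf{Step 3: Almost sure growth.}
Fix $u,v>0$ and put $J_s:=J(su,sv)$. Any two points of this ray are joined by an increasing broken line. Hence $|J_s|^{-\delta}$ is a supermartingale and $|J_s|^2$ is a submartingale for $(\cF_{su,sv})_s$. Doob's inequalities and the bounds just proved give, for suitable $c',C'>0$ and all $n\in\mathbb N$,
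\[
\bP\Big(\inf_{s\geq n}|J_s|\leq\eee^{c'n\sqrt{uv}}\Big)+\bP\Big(\sup_{s\leq n}|J_s|\geq\eee^{C'n\sqrt{uv}}\Big)\leq C\eee^{-cn\sqrt{uv}}.
\]
The Borel--Cantelli lemma yields \eqref{eq:lyap}.
\end{proof}

\appendix
\section{Results from Rough Path Theory}

Fix $\alpha\in(\frac13,\frac12)$. A piecewise smooth path $b:[0,T]\to\bR^d$ has the lift $\bb=(b,b^{(2)})$, where $b^{(2)}(r,s):=\int_r^s(b-b(r))\otimes\vd b$. A \emph{rough path} is an element of the completion of the set of such lifts for the distance
\[
\|b-\tilde b\|_\alpha+\|b^{(2)}-\tilde b^{(2)}\|_{2\alpha}.
\]
We set $\|\bb\|_{[0,T]}:=\|b\|_\alpha+\|b^{(2)}\|_{2\alpha}^{1/2}$.

A \emph{controlled path} is a path $X$ together with a Gubinelli derivative $X'=(X'_k)$, such that the norm
\[
|X(0)|+|X'(0)|+\|X'\|_\alpha+\|X^\sharp\|_{2\alpha}
\]
is finite, where $X^\sharp(r,s):=X(s)-X(r)-X'_k(r)(b^k(s)-b^k(r))$. These paths form the Banach space $\cD_\bb$. If $\bb^n\to\bb$ and $X^n\in\cD_{\bb^n}$, then $X^n\to X$ means that the four objects in this norm converge.

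We use the following results of Lyons and Gubinelli \cite{Gub}. Proofs are given in \cite[Chapters 3--9]{FH}.

\begin{itemize}
\item[(R1)] Products, compositions with smooth functions whose derivatives grow polynomially, and the integral $X\mapsto\int_0^\cdot X_k\ud\bb^k$ preserve $\cD_\bb$. Gubinelli derivatives follow the chain rule, and that of the integral is $X$. These operations are jointly continuous in $(\bb,X)$ and polynomially bounded in $\|\bb\|$ and $\|X\|$. By Taylor's formula with integral remainder, they are also smooth on $\cD_\bb$, with polynomially bounded derivatives.
\item[(R2)] Let $\cV_i$ be smooth vector fields on a Banach space. Suppose that they and their first four derivatives are bounded by $\Lambda\geq1$ on the unit ball around $Z_0$, and that $\|\ba\|\leq\Lambda$. Then $\vd Z=\cV_i(Z)\ud\ba^i$, $Z(0)=Z_0$, has a unique solution on $[0,c\Lambda^{-2/\alpha}]$. (Scaling reduces this to $\Lambda=1$.) As a controlled path, the solution is locally Lipschitz in $(Z_0,\ba)$, with a constant depending only on $\Lambda$. If the bounds hold on the whole space, the solution is global and its controlled norm is polynomial in $\|\ba\|$.
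\item[(R3)] If $B=\int h\ud\bb$, then $\int B\otimes h\ud\bb$ defines a lift $\bB$ which is continuous in $(\bb,h)$. The map $(X,X')\mapsto(X,X'h)$ is bounded from $\cD_\bB$ to $\cD_\bb$, and $\int X\ud\bB=\int Xh\ud\bb$.
\item[(R4)] The Stratonovich lift $\bb$ of a Brownian motion is almost surely the limit of its dyadic piecewise linear approximations, and $\|\bb\|_{[0,T]}$ has moments of all orders. Almost surely, every element of $\cD_\bb$ is determined by its underlying path. Finite-dimensional equations driven by $\bb$ agree with the corresponding Stratonovich equations.
\end{itemize}

\begin{lemma}\label{lem:stability}
Let $\cV_i$ be vector fields built from the operations in \textup{(R1)}. Suppose that $\ba^n\to\ba$, $\bb^n\to\bb$ and $Z_0^n\to Z_0$, where $Z_0^n\in\cD_{\bb^n}$. Suppose that the solution of $\vd Z=\cV_i(Z)\ud\ba^i$ in $\cD_\bb$, started from $Z_0$, exists on $[0,u_0]$. Then the corresponding solutions $Z^n$ exist on $[0,u_0]$ for large $n$, and $Z^n(u)\to Z(u)$ uniformly in $u$.
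\end{lemma}
\begin{proof}
Let $\mathcal E$ be the space of convergent sequences $(X^n)$ with $X^n\in\cD_{\bb^n}$. It is a Banach space for the supremum norm. By (R1), the vector fields act on $\mathcal E$ termwise, and are smooth there with polynomially bounded derivatives.

Apply (R2) in $\mathcal E$, with the initial value $(Z_0^n)$ and the driver $\ba$. The components of the solution solve the equation in $\cD_{\bb^n}$, and their limit is $Z$. The convergence is uniform in $u$, because a continuous path in $\mathcal E$ has compact range. By (R2), replacing $\ba$ by $\ba^n$ changes the $n$-th component by $o(1)$.

After discarding finitely many $n$, the time step depends only on $\sup_{u\leq u_0}\|Z(u)\|$, $\|\ba\|$ and $\|\bb\|$. Finitely many steps therefore reach $u_0$.
\end{proof}

The last lemma is a local version of the usual comparison between rough and It\^o integrals, see \cite[Chapter 5]{FH}.

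\begin{lemma}\label{lem:ito}
Let $b$ be a Brownian motion in some filtration, and let $\sigma$ be a stopping time. Let $(X,X')$ be adapted, and controlled by $\bb$ on every compact subinterval of $[0,\sigma)$. Then almost surely, for all $v<\sigma$,
\[
\int_0^vX_k\ud\bb^k=\int_0^vX_k\ud b^k+\frac12\int_0^v(X_k)'_k\ud r.
\]
\end{lemma}
\begin{proof}
The left hand side is the limit, over partitions into intervals $[r,s]$, of
\[
\sum\Big(X_k(r)\big(b^k(s)-b^k(r)\big)+(X_k)'_l(r)\,b^{(2)}_{lk}(r,s)\Big).
\]
On $\{v<\sigma\}$, the sums of the first terms converge in probability to the It\^o integral. The matrix $b^{(2)}(r,s)$ is the sum of $\frac12(s-r)I$, which produces the drift, and the iterated It\^o integral. Restrict the contribution of the latter to the intervals with $r<\sigma$ and $|X'(r)|\leq n$. It is then a sum of orthogonal terms, whose variance is at most $Cn^2v$ times the mesh of the partition. We let the mesh tend to zero, and then $n\to\infty$.
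\end{proof}

\end{document}
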